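# The Galois group of a random integer matrix is the full symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ random integer matrix, symmetric or not, whose off-diagonal entries are drawn independently from any fixed nonconstant law. We prove that the characteristic polynomial of $A$ is irreducible with Galois group $S_n$, with probability tending to 1. This includes random sign matrices and adjacency matrices of random graphs. Excluding the alternating group was open even under the extended Riemann hypothesis. The proof uses the character-sum approach of Gorodetsky and Rodgers, together with an entropy inequality that makes this approach applicable to non-uniform matrices.

## 1. Introduction

Fix a nonconstant integer-valued random variable $\xi$. We consider two models of an $n\times n$ matrix $A_n$.

* **Model (I).** The off-diagonal entries are independent copies of $\xi$.
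* **Model (S).** The matrix is symmetric, and the entries above the diagonal are independent copies of $\xi$.

In both models the diagonal entries are integer-valued and independent of each other and of the other entries. Their laws are arbitrary, and they may be constant. Put $f_n=\det(T-A_n)\in\mathbb Z[T]$.

**Theorem 1.** *In either model, with probability $1-o(1)$ as $n\to\infty$, the polynomial $f_n$ is irreducible over $\mathbb Q$, its Galois group is $S_n$, and some prime divides its discriminant exactly once.*

In particular, the characteristic polynomial of almost every graph has Galois group $S_n$.

### Previous results

Irreducibility was conjectured by Babai in the 1970s and by Vu and Wood in 2009; see [E].

Eberhard [E] treated non-symmetric matrices with i.i.d. finitely supported entries. He proved that $f_n$ is irreducible with Galois group containing $\mathrm{Alt}(n)$, with high probability, under either of two assumptions: the extended Riemann hypothesis (ERH), or uniformity of $\xi$ modulo a product of four distinct primes. He left open the problem of distinguishing $\mathrm{Alt}(n)$ from $S_n$, and asked for analogues for symmetric matrices and graphs.

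Ferber, Jain, Sah and Sawhney [FJSS] proved irreducibility for symmetric sign matrices with random diagonal, under ERH. Factors of small degree were excluded unconditionally in various models by O'Rourke and Wood [OW] and by Xiang [X].

Recent preprints of Cureton and Thorner (see the account in [Ba]) and of Liu [L] assert a zero-free half-plane for all Dedekind zeta functions. Such a half-plane should be able to replace ERH in [E] and [FJSS], so we regard the conclusions of those papers as known. We do not use these preprints.

For polynomials with independent bounded coefficients, Blachar, Breuillard and Kozma [BBK] showed that the discriminant is unlikely to be a square when the coefficient law has Rényi entropy above 12. Their theorem does not apply to characteristic polynomials.

### What is new

To our knowledge, the following parts of Theorem 1 were not known even under ERH:

1. the exclusion of $\mathrm{Alt}(n)$, which answers Eberhard's question;
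2. the determination of the Galois group for symmetric matrices and for graphs;
3. the absence of any boundedness or moment assumption on $\xi$.

We claim no rate of convergence, whereas [E] and [FJSS] give strong rates for their conclusions.

### Method

Gorodetsky and Rodgers [GR] regard the probability that a Haar-random matrix over a finite field has characteristic polynomial $h$ as an arithmetic function of $h$. It is a product of local factors, and it can be analysed using characters of $\mathbb F_p[T]$ and Weil's Riemann hypothesis. Section 5 applies this idea when only the last row and column are uniform.

Our main new tool, Theorem 2, shows that events which are rare in that model are also rare in the original one. This controls irreducible factors of every degree modulo any fixed large prime. For independent coefficients, [BBK] identify the lack of such control, the "entropy bound", as the obstacle to a direct argument.

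The use of several primes follows Bary-Soroker and Kozma [BK] and [E]. Looking for a prime at which there is a single double root is also the strategy of [BBK].

### Results used

Besides standard algebra and probability, we use four results.

* **(W)** (Weil; see [GR, §2.1].) If $\chi$ is a nonprincipal Dirichlet character modulo $D\in\mathbb F_p[T]$, then $\sum_{h\text{ monic}}\chi(h)u^{\deg h}$ is a polynomial of degree less than $\deg D$. Its inverse roots have modulus at most $\sqrt p$.
* **(H)** ([O, Chapter 10].) Let $\Omega$ be a finite set. If $F:\Omega^N\to\mathbb R$ is a sum of functions that each depend on at most $k$ coordinates, then $\|F\|_4\le B^k\|F\|_2$ for the uniform probability measure, where $B=B(|\Omega|)$.
* **(EFG)** ([EFG].) For $1\le k\le n/2$, the proportion of permutations in $S_n$ with an invariant set of size $k$ is $O(k^{-0.086})$.
* **(LP)** ([LP].) The proportion of permutations in $S_n$ that lie in a transitive subgroup other than $S_n$ and $\mathrm{Alt}(n)$ tends to 0.

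Throughout, fix integers $s\ne t$ that $\xi$ takes with probability at least $\alpha>0$ each, and put $\tau=t-s$. We regard the matrices $A_N$ as the upper left corners of one infinite array. All estimates are uniform in the laws of the diagonal entries.

## 2. A transfer theorem

Fix an odd squarefree $q>1$ coprime to $\tau$, and put $R=\mathbb Z/q\mathbb Z$. In this section all entries are reduced modulo $q$, and constants may depend on $\xi$ and $q$. Write

$$A_{N+1}=\begin{pmatrix}A_N&b\\ c^{\mathsf T}&\zeta\end{pmatrix}.$$

We define the *border* $v$ and some related objects as follows.

| | Model (I) | Model (S) |
|---|---|---|
| alphabet $\Omega$ | $R^2$ | $R$ |
| border $v\in V_N=\Omega^N$ | $(b,c)$ | $b$ |
| matrix space $\mathcal M_N$ | all matrices | symmetric matrices |
| group $G_N$ | $\mathrm{GL}_N(R)$ | $\{g:g^{\mathsf T}g=I\}$ |
| action on $V_N$ | $(gb,g^{-\mathsf T}c)$ | $gb$ |

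The group acts on $\mathcal M_N$ by conjugation. The coordinates $v(j)\in\Omega$ are i.i.d., with a law that we call $\nu$, and are independent of $A_N$. For fixed $\zeta$, the characteristic polynomial of $A_{N+1}$ is a $G_N$-invariant function of $(A_N,v)$.

Let $\mathbb P^\circ$ denote the law under which $A_N$ is unchanged and $v$ is uniform on $V_N$ and independent of $A_N$.

**Theorem 2.** *There is $C=C(\xi,q)$ such that, for every $N\ge1$, every $0<\eta<1$, and every $G_N$-invariant set $E\subseteq\mathcal M_N\times V_N$,*

$$\mathbb P^\circ(E)\le\eta\quad\Longrightarrow\quad\mathbb P(E)\le\frac{C}{\log(1/\eta)}.$$

The proof observes $A_N$ together with many independent borders in a random basis. Conditioning on many samples to reduce correlations is an idea from [M, RT]. The link between hypercontractivity and entropy goes back to [AG].

### 2.1 An entropy identity

Write $\mathbf H$ for Shannon entropy and $\mathbf I$ for mutual information. For a random element $X$ of a specified finite set $\mathcal X$, define its deficiency by

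$$\operatorname{def}(X\mid Y)=\log|\mathcal X|-\mathbf H(X\mid Y).$$

Deficiency is nonnegative and satisfies the chain rule. Moreover,

$$\operatorname{def}(X\mid Y,Z)-\operatorname{def}(X\mid Y)=\mathbf I(X;Z\mid Y)\ge0.$$

Take $g$ uniform in $G_N$ and $v_1,v_2,\ldots$ with law $\nu^{\otimes N}$, independent of each other and of $A_N$. Put

$$Y_m=g\cdot(A_N,v_1,\ldots,v_m)\in\mathcal M_N\times V_N^m,\qquad D(N,m)=\operatorname{def}(Y_m),$$

with $D(0,m)=0$. Then

$$d_m:=D(N,m+1)-D(N,m)=\operatorname{def}(gv_{m+1}\mid Y_m)\ge d_0\ge0.\tag{1}$$

Our aim is to prove $d_0=O(1)$.

Let $e\in V_N$ be $(e_N,e_N)$ in model (I) and $e_N$ in model (S), where $e_N$ is the last standard basis vector. Put

$$X=ge\in V_N,\qquad \delta=\log|\Omega|-\mathbf H(\nu),\qquad a_m=\operatorname{def}(X\mid Y_m)-m\delta.$$

**Lemma 3.** *Uniformly for $N\ge1$ and $m\ge0$,*

$$a_m=D(N-1,m+1)-D(N,m)+O(1).$$

*Proof.* The orbit of $e$ is $\{c^{\mathsf T}b=1\}$ in model (I). In model (S) it is $\{b^{\mathsf T}b=1\}$, by Witt's theorem. Modulo each prime $p\mid q$ these sets have density at least $1/(2p)$. Hence $\operatorname{def}(X)=O(1)$.

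The stabiliser of $e$ is $G_{N-1}$. Given $X=x$, we can write $g=g_xg'$ with $g_x$ fixed and $g'$ uniform in $G_{N-1}$. After applying $g_x^{-1}$, the variable $Y_m$ splits into three independent parts:

* the image under $g'$ of $A_{N-1}$ and of $m+1$ independent vectors with law $\nu^{\otimes(N-1)}$, namely the border of $A_{N-1}$ in $A_N$ and the truncations of the $v_i$;
* the coordinates $v_1(N),\ldots,v_m(N)$;
* the last diagonal entry.

Thus $\operatorname{def}(Y_m\mid X)=D(N-1,m+1)+m\delta+O(1)$. The lemma follows from

$$\operatorname{def}(X\mid Y_m)=\operatorname{def}(X)+\operatorname{def}(Y_m\mid X)-\operatorname{def}(Y_m).\qquad\square$$

### 2.2 A weighted hypercontractive inequality

Write $V=V_N$. Define a $G_N$-invariant pairing $V\times V\to\Omega$ by

$$\langle(b,c),(y,y')\rangle=(y'^{\mathsf T}b,\;y^{\mathsf T}c)\ \text{ in model (I)},\qquad \langle b,y\rangle=y^{\mathsf T}b\ \text{ in model (S)}.$$

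In both cases $\langle v,e\rangle=v(N)$. For $\mathbf v=(v_1,\ldots,v_m)$, define a measure on $V$ by

$$\rho_{\mathbf v}(x)=\frac1{|V|}\prod_{i=1}^m|\Omega|\,\nu(\langle v_i,x\rangle).$$

For $\omega\in\Omega$, let $v^\omega$ be $v_{m+1}$ with its last coordinate replaced by $\omega$. In model (I) we identify $s,t$ with $(s,s),(t,t)\in\Omega$. Then $v^t=v^s+\tau e$ in both models.

For $\Phi:V\to\mathbb R$, put $U\Phi(x)=\mathbb E\,\Phi(v^s+\tau x)$. Let $K(\mathbf v)$ be the norm of $U$ as a map $L^2(V)\to L^\beta(\rho_{\mathbf v})$, where $L^2(V)$ carries the uniform probability measure.

**Lemma 4.** *There are constants $\beta>2$ and $\varepsilon>0$ such that, whenever $m\le\varepsilon N$,*

$$\mathbb E K(\mathbf v)=O(1),\qquad \mathbb E\rho_{\mathbf v}(V)\le2.$$

*Proof.* Since $\tau$ is a unit, there is $\theta\in(0,1)$ with $|\hat\nu(\chi)|\le\theta$ for every nontrivial character $\chi$ of $\Omega$. Put $\beta=2+\gamma$, where $\gamma,\varepsilon\in(0,1)$ are so small that

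$$B^\gamma\le\theta^{-1/2},\qquad |\Omega|^{\varepsilon+\gamma}\le\min(\theta^{-\alpha/16},e^{\alpha/16}).$$

Every $F:V\to\mathbb R$ satisfies the crude bound

$$\|F\|_{L^\beta(\rho_{\mathbf v})}\le|\Omega|^m|V|^{1/2-1/\beta}\|F\|_2\le|\Omega|^{(\varepsilon+\gamma)N}\|F\|_2.\tag{2}$$

The *weight* of a character of $\Omega^N$ is the number of coordinates on which it is nontrivial. Fix characters $\chi_1,\ldots,\chi_m$ of $\Omega$, not all trivial, and consider the character $x\mapsto\prod_i\chi_i(\langle v_i,x\rangle)$. It is nontrivial on coordinate $j$ with probability at least $\alpha$, independently over $j$. Indeed, changing a suitable entry of a suitable $v_i(j)$ from $s$ to $t$ changes its $j$th component.

Call $\mathbf v$ *good* if all these characters have weight greater than $\alpha N/2$. By Chernoff's bound,

$$\mathbb P(\mathbf v\text{ is not good})\le|\Omega|^me^{-\alpha N/8}\le e^{-\alpha N/16}.$$

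Both $K(\mathbf v)$ and $\rho_{\mathbf v}(V)$ are always at most $e^{\alpha N/16}$. Hence the tuples that are not good contribute at most 1 to each expectation.

Now let $\mathbf v$ be good. Expanding each factor $|\Omega|\nu$ in characters shows that $\rho_{\mathbf v}$ and the uniform measure give the same integral to every character of weight at most $\alpha N/2$. In particular $\rho_{\mathbf v}(V)=1$.

Let $F$ be a real-valued combination of characters of weight exactly $k$. We claim that

$$\|F\|_{L^\beta(\rho_{\mathbf v})}\le\theta^{-k/2}\|F\|_2.\tag{3}$$

If $k>\alpha N/8$, this follows from (2). If $k\le\alpha N/8$, then the integrals of $F^2$ and $F^4$ against $\rho_{\mathbf v}$ equal their uniform integrals. By (H) and interpolation between the exponents 2 and 4, the left side of (3) is at most $B^{\gamma k}\|F\|_2$. This proves (3).

Finally, decompose $\Phi=\sum_k\Phi_k$ by weight. The operator $U$ preserves weights, and $\|U\Phi_k\|_2\le\theta^{k-1}\|\Phi\|_2$. Therefore $K(\mathbf v)\le\sum_{k\ge0}\theta^{k/2-1}=O(1)$. $\square$

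### 2.3 Entropy contraction

**Lemma 5.** *There are positive constants $C_1,C_2$ such that, whenever $m\le\varepsilon N$, we have $a_m\ge-\log2$ and*

$$d_m\le\frac2\beta\,a_m+C_1(a_{m+1}-a_m)+C_2.\tag{4}$$

*Proof.* Write $Y=Y_m$ and $Z^\omega=gv^\omega$, and put $I_\omega=\mathbf I(X;Z^\omega\mid Y)$. The measure $\rho=\rho_{g\mathbf v}$ is determined by $Y$. Let $p_X,p_s,p_t,p_{X,s}$ be the conditional mass functions, given $Y$, of $X$, $Z^s$, $Z^t$ and $(X,Z^s)$.

Since $\langle gv_i,X\rangle=v_i(N)$, we have $\rho(X)>0$ almost surely, and

$$\mathbb E\log\frac{p_X(X)}{\rho(X)}=\operatorname{def}(X\mid Y)-m\delta=a_m.\tag{5}$$

Jensen's inequality gives $-a_m\le\log\mathbb E\rho(V)\le\log2$.

Given $Y$, define $F=(p_X/\rho)^{1-1/\beta}$ on the support of $\rho$, and $\Phi=(|V|p_t)^{1/2}$. Then $\|\Phi\|_2=1$, and $F$ has norm 1 in $L^{\beta/(\beta-1)}(\rho)$. Put

$$Q=\frac{\rho(X)\,p_s(Z^s)\,F(X)\,\Phi(Z^t)}{p_{X,s}(X,Z^s)}.$$

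Since $Z^t=Z^s+\tau X$,

$$\mathbb E[Q\mid Y]\le\sum_x\rho(x)F(x)\sum_zp_s(z)\Phi(z+\tau x).$$

The vector $v^s$ is independent of $(g,A_N,\mathbf v)$, so the inner sum equals $\mathbb E[\,U(\Phi\circ g)(g^{-1}x)\mid Y]$. Also $\rho(gx)=\rho_{\mathbf v}(x)$. The inequalities of Hölder and Minkowski therefore give $\mathbb E[Q\mid Y]\le\mathbb E[K(\mathbf v)\mid Y]$.

By Lemma 4 and Jensen's inequality, $\mathbb E\log Q\le O(1)$. By (5),

$$\mathbb E\log Q=-I_s-\frac{a_m}{\beta}+\frac12\operatorname{def}(Z^t\mid Y).$$

Hence

$$\operatorname{def}(Z^t\mid Y)\le\frac2\beta\,a_m+2I_s+O(1).\tag{6}$$

We now pass to $Z=gv_{m+1}$. This is $Z^\omega$ with $\omega$ drawn from $\nu$, independently of $X$, $Y$ and the family $(Z^\omega)_{\omega\in\Omega}$. Each difference $Z^\omega-Z^{\omega'}$ is a function of $X$, so $d^*=\operatorname{def}(Z^\omega\mid X,Y)$ does not depend on $\omega$. By concavity of entropy,

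$$d_m\le\sum_\omega\nu(\omega)\operatorname{def}(Z^\omega\mid Y)=d^*-\sum_\omega\nu(\omega)I_\omega.\tag{7}$$

Revealing $\omega$ lowers entropy by at most $\mathbf H(\nu)$, so $d^*\le\operatorname{def}(Z\mid X,Y)+\mathbf H(\nu)$. Together with (7), this gives

$$\sum_\omega\nu(\omega)I_\omega\le\mathbf I(X;Z\mid Y)+\mathbf H(\nu)=a_{m+1}-a_m+\log|\Omega|.$$

As $\nu(s),\nu(t)\ge\alpha^2$, both $I_s$ and $I_t$ are at most $\alpha^{-2}(a_{m+1}-a_m+\log|\Omega|)$. Finally, (7) gives $d_m\le d^*=\operatorname{def}(Z^t\mid Y)+I_t$. Combining this with (6) proves (4), with $C_1=3\alpha^{-2}$. $\square$

### 2.4 Proof of Theorem 2

Choose $z\in(0,1)$ so close to 1 that

$$\lambda:=\frac2\beta+C_1(z^{-1}-1)<1.$$

Put $\widetilde D(N,m)=\sum_{j\ge0}z^jD(N,m+j)$, and define $\widetilde a_m$ and $\widetilde d_m$ in the same way.

Let $N\ge1$ and $m\le\varepsilon N/2$. We sum (4) at the indices $m+j$, with weights $z^j$. When $m+j>\varepsilon N$, the trivial bounds on deficiencies show that (4) holds with $C_2$ replaced by $O(N+m+j)=O(j)$. These errors have weighted sum $O(1)$. Also

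$$\sum_{j\ge0}z^j(a_{m+j+1}-a_{m+j})=(z^{-1}-1)\widetilde a_m-z^{-1}a_m,$$

and $a_m\ge-\log2$. We obtain $\widetilde d_m\le\lambda\widetilde a_m+O(1)$. By Lemma 3, this says

$$\widetilde D(N,m+1)\le\lambda\widetilde D(N-1,m+1)+(1-\lambda)\widetilde D(N,m)+C_3\qquad(0\le m\le\varepsilon N/2).\tag{8}$$

First take $m=0$. Since $\widetilde D(N,0)\le\widetilde D(N,1)$, we get $\widetilde D(N,1)\le\widetilde D(N-1,1)+C_3/\lambda$. Hence $\widetilde D(N,0)\le C_3N/\lambda$.

Next choose $0<\varepsilon'\le\varepsilon/4$ with $\lambda e^{\varepsilon'}+(1-\lambda)e^{-1}\le1$. We claim that, for a large constant $C_4\ge C_3/\lambda$,

$$\widetilde D(N,m)\le C_4\bigl(N+m+e^{m-\varepsilon'N}\bigr)\qquad(N,m\ge0).\tag{9}$$

This holds for $m=0$. If $m>\varepsilon N/2$, it follows from the trivial bound $\widetilde D(N,m)=O(m^2)$, because $m-\varepsilon'N\ge m/2$.

For $1\le m\le\varepsilon N/2$ we use induction on $N+m$. Apply (8) with $m-1$ in place of $m$. The linear terms contribute $C_4(N+m-1)+C_3\le C_4(N+m)$. The exponential terms contribute at most $C_4e^{m-\varepsilon'N}$, by the choice of $\varepsilon'$. This proves (9).

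Take $m=\lceil\varepsilon'N\rceil$. By (1) and (9),

$$m\,d_0\le D(N,m)\le\widetilde D(N,m)=O(m),$$

so $d_0=O(1)$.

The number $d_0$ is the relative entropy of the law of $g\cdot(A_N,v)$ under $\mathbb P$ with respect to its law under $\mathbb P^\circ$. Applying the data processing inequality to the indicator of the invariant set $E$ gives

$$\mathbb P(E)\log(1/\eta)\le d_0+\log2.\qquad\square$$

## 3. Factors of small degree

From now on, $o(1)$ refers to the matrix size tending to infinity with all primes fixed. The constants in terms such as $O(1/p)$ and $O(p^{-2})$ are absolute.

Let $\Lambda_N$ be $\mathbb Z^N$, viewed as a $\mathbb Z[T]$-module with $T$ acting as $A_N$. We count surjections from $\Lambda_N$ to small modules, following Wood's moment method [Wo]. Related $\mathbb Z[T]$-module computations appear in [CY, LV, X]. We need slowly growing targets, so we give a proof.

For a finite $\mathbb Z[T]$-module $H$, put $\mathfrak b(H)=1$ in model (I). In model (S), let $\mathfrak b(H)$ be the number of skew-symmetric biadditive forms $\mathcal B:H\times H\to\mathbb R/\mathbb Z$ with $\mathcal B(Tx,y)=\mathcal B(x,Ty)$.

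**Lemma 6.** *Fix an odd $q$ coprime to $\tau$. Uniformly over modules with $qH=0$ and $|H|\le\exp((\log N)^3)$,*

$$\mathbb E\,\#\operatorname{Sur}(\Lambda_N,H)=\mathfrak b(H)+o(1).$$

*Proof.* A surjection is a tuple $u\in H^N$ that generates $H$ as a group and satisfies $\sum_iA_{ij}u_i=Tu_j$ for all $j$. Put $\widehat H=\operatorname{Hom}(H,\mathbb R/\mathbb Z)$ and $\mathrm e(x)=e^{2\pi ix}$. By Fourier inversion, the expectation is

$$|H|^{-N}\sum_{u\text{ generating}}\ \sum_{w\in\widehat H^N}\mathbb E\,\mathrm e\Bigl(\sum_{i,j}A_{ij}w_j(u_i)\Bigr)\,\mathrm e\Bigl(-\sum_jw_j(Tu_j)\Bigr).\tag{10}$$

Put $x_{ij}=w_j(u_i)$ in model (I), and $x_{ij}=w_j(u_i)+w_i(u_j)$ in model (S). Call $(u,w)$ *null* if all the $x_{ij}$ vanish, including those with $i=j$.

Form a graph by joining $i\ne j$ when $x_{ij}\ne0$ or $x_{ji}\ne0$. The summand in (10) has modulus at most $\theta^{\#\text{edges}}$ for some $\theta=\theta(\xi,q)\in(0,1)$. The number of subgroups of $H\times\widehat H$ and the number of biadditive forms on $H$ are both at most $\exp(O((\log N)^6))$.

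*Non-null terms.* Put $\ell=\lceil N^{3/4}\rceil$. We prune a list of group elements as follows. While some proper subgroup of its span contains all but fewer than $\ell$ of its members, delete the exceptional members. Each round at least halves the span. At the end, every proper subgroup of the remaining span omits at least $\ell$ remaining members.

Let $z_i=(u_i,w_i)$. In model (S), prune the list $(z_i)$ and call the remaining span $\Pi$. In model (I), prune $(u_i)$ and $(w_i)$ separately, and let $\Pi$ be the product of the two remaining spans. In both cases at most $2\ell\log_2|H|$ of the $z_i$ lie outside $\Pi$.

Let $\Pi^\perp$ be the annihilator of $\Pi$ for the perfect pairing $((u,w),(u',w'))\mapsto w(u')+w'(u)$. Thus $|\Pi||\Pi^\perp|=|H|^2$. Put $J=\{j:z_j\notin\Pi^\perp\}$. By the pruning property, each $j\in J$ has at least $\ell-1$ neighbours. So the summand has modulus at most $\theta^{(\ell-1)|J|/2}$. There are three cases.

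* If $\Pi\not\subseteq\Pi^\perp$, the pruning property gives $|J|\ge\ell$. These terms contribute at most $|H|^N\theta^{\ell(\ell-1)/2}=o(1)$ to (10).
* If $\Pi\subsetneq\Pi^\perp$, then $|\Pi|\le|H|/\sqrt3$. Each such $\Pi$ contributes at most $3^{-N/2}(1+N|H|^2)^{2\ell\log_2|H|}$. The total is $o(1)$.
* If $\Pi=\Pi^\perp$, then $|\Pi|=|H|$, and a non-null pair has $J\ne\emptyset$. Each such $\Pi$ contributes at most $(1+|H|\theta^{(\ell-1)/2})^N-1$. The total is again $o(1)$.

*Null terms.* Here the expectation in (10) equals 1; in model (S) this uses that $|H|$ is odd. A uniform $u$ fails to generate $H$ with probability at most $3^{-N}\exp(O((\log N)^6))$.

In model (I), a null pair with $u$ generating has $w=0$. These terms contribute $1+o(1)$.

In model (S), let $(u,w)$ be null with $u$ generating. If $\sum c_ju_j=0$, then $\sum c_jw_j$ vanishes on every $u_i$, and so is zero. Hence the null pairs with a given generating $u$ correspond bijectively to skew forms $\mathcal B$, via $w_j=\mathcal B(u_j,\cdot)$. They contribute

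$$\sum_{\mathcal B}\bigl(\mathbb E_{x\in H}\,\mathrm e(-\mathcal B(x,Tx))\bigr)^N+o(1).$$

The quadratic form $\mathcal B(x,Tx)$ has polarisation $\mathcal B(x,Ty)-\mathcal B(Tx,y)$. If the polarisation vanishes, the average is 1. Otherwise its radical has index at least 3, and squaring the average shows that its modulus is at most $3^{-1/2}$. The total is therefore $\mathfrak b(H)+o(1)$. $\square$

We write $\Lambda_N\twoheadrightarrow H$ for the event that a surjection exists.

**Corollary 7.** *For targets as in Lemma 6, the following hold.*

1. *If $H=\mathbb Z[T]/I$, then $\mathbb P(\Lambda_N\twoheadrightarrow H)\le(1+o(1))/|H^\times|$, uniformly in $H$.*
2. *If $k=\mathbb Z[T]/\mathfrak m$ is a field, then $\mathbb P(\Lambda_N\twoheadrightarrow k^2)=O(|k|^{-3})$ for large $N$, uniformly in $k$.*
3. *If $H=\mathbb Z[T]/I$ is fixed and has $j$ maximal ideals, all of index at least $p_0$, then*
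$$\mathbb P(\Lambda_N\twoheadrightarrow H)=\frac{1+O_j(1/p_0)+o(1)}{|H|}.$$

*Proof.* On $H=\mathbb Z[T]/I$, a form counted by $\mathfrak b(H)$ in model (S) satisfies $\mathcal B(x,y)=\mathcal B(1,xy)$. It is both symmetric and skew, so it vanishes. On $H\oplus k$, such a form is therefore determined by the character $\mathcal B(1,\cdot)$ of $k$. Hence, in both models,

$$\mathfrak b(H)=1,\qquad\mathfrak b(H\oplus k)\le|k|.$$

The automorphism group of the target acts freely on surjections. This gives (1) and (2).

For (3) it remains to prove the lower bound. If $\dim_k\Lambda_N/\mathfrak m\Lambda_N\le1$ for every maximal $\mathfrak m\supseteq I$, then $\Lambda_N/I\Lambda_N$ is cyclic. The number of surjections onto $H$ is then 0 or $|H^\times|$.

If instead this dimension is at least 2 for some $\mathfrak m$, every surjection onto $H$ extends in at least $|k|^2-|k|$ ways to a surjection onto $H\oplus k$: adjoin any map to $k$ that does not factor through it. Consequently

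$$|H^\times|\,\mathbb P(\Lambda_N\twoheadrightarrow H)\ge1-\sum_{\mathfrak m\supseteq I}\frac{|k|}{|k|^2-|k|}-o(1).$$

Now use $|H^\times|=|H|\prod_{\mathfrak m\supseteq I}(1-1/|k|)$. $\square$

## 4. Regular matrices

Call a prime $p$ *admissible* if $p>\max(|\tau|,100)$, and fix such a prime. The letter $P$ denotes a monic irreducible polynomial in $\mathbb F_p[T]$, and $|P|=p^{\deg P}$. Put $L=(\log n)^2$. Call $P$ *small* if $\deg P\le L$, and *large* otherwise.

Let $A$ be a matrix over $\mathbb F_p$ with characteristic polynomial $f_A$. Let $F_0$ be the product of the prime powers $P^e\,\|\,f_A$ with $P$ small and $e\ge2$. Call $A$ *regular* if:

* **(R1)** $A$ has a cyclic vector;
* **(R2)** $\deg F_0\le2$;
* **(R3)** $\sum_{P\mid f_A}1/|P|\le p$.

**Lemma 8.** *Each of $A_{n-1}$ and $A_n$ is regular modulo $p$ with probability $1-O(p^{-2})-o(1)$.*

*Proof.* We treat $A_n$; the argument for $A_{n-1}$ is the same. The *corank at $P$* of a matrix $A$ is the corank of $\vartheta-A$ over $\mathbb F_p(\vartheta)$, where $P(\vartheta)=0$. Condition (R1) says that all these coranks are at most 1. By Corollary 7(2), the probability that it fails at some small $P$ is $O(\sum_P|P|^{-3})=O(p^{-2})$.

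For large $P$ we use Theorem 2 with $q=p$. Let $r_N$ be the maximum corank of $A_N$ at a large $P$. For $1\le N<n$, let $E_N$ be the event that, for some large $P\mid f_N$, either $b$ lies in the column space of $\vartheta-A_N$ or $c^{\mathsf T}$ lies in its row space. This event is $G_N$-invariant.

The image of $\mathbb F_p^N$ in the cokernel of $\vartheta-A_N$ is stable under multiplication by $\vartheta$, since $\vartheta x\equiv A_Nx$ there. It is therefore the whole cokernel. Thus a uniform $b$ lies in the column space with probability at most $1/|P|$, and the same holds for $c$. So $\mathbb P^\circ(E_N)\le2np^{-L}$. For large $n$, Theorem 2 gives

$$\mathbb P(E_N)=O_{\xi,p}(1/L)\qquad(1\le N<n).$$

We always have $r_{N+1}\le r_N+1$. Outside $E_N$, adding the border increases the rank by 2 at every large $P\mid f_N$. Hence $r_{N+1}\le\max(r_N-1,1)$ outside $E_N$.

Suppose $r_n\ge2$. Let $j\ge1$ be least with $r_{n-j}\le1$; it exists because $r_1\le1$. Each of the last $j$ steps ends at a value at least 2. So each of these steps either decreases $r$, or lies in the corresponding event $E_N$ and increases $r$ by at most 1. The net change is positive, so more than half of $E_{n-j},\ldots,E_{n-1}$ occur. In particular,

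$$\sum_{i=1}^{n-1}\frac{\mathbf 1_{E_{n-i}}}{i}\ge\frac12.$$

By Markov's inequality this has probability $O_{\xi,p}((\log n)/L)=o(1)$. This settles (R1).

If (R1) holds and (R2) fails, then $\Lambda_n\twoheadrightarrow\mathbb F_p[T]/D$ for some $D$ of the form

$$P^2\ \ (2\le\deg P\le L),\qquad(T-a)^3,\qquad\text{or}\qquad(T-a)^2(T-a')^2.$$

By Corollary 7(1), this has total probability $O(p^{-2})$. The same corollary gives

$$\mathbb E\sum_{P\mid f_n}\frac1{|P|}\le O\Bigl(\sum_P|P|^{-2}\Bigr)+np^{-L}=O(1/p)+o(1).$$

Markov's inequality now handles (R3). $\square$

## 5. One uniform border

For a set $\mathcal T$ of partitions of $n$, let $\pi_n(\mathcal T)$ be the proportion of permutations in $S_n$ with cycle type in $\mathcal T$. The *type* of a squarefree polynomial is the partition formed by the degrees of its irreducible factors.

**Lemma 9.** *Let $p$ be admissible and $N=n-1$. Fix a regular $A\in\mathcal M_N$ over $\mathbb F_p$ and a corner entry $\zeta$. Add a uniform border, and let $h$ be the resulting characteristic polynomial. Uniformly in $A$, $\zeta$ and $\mathcal T$:*

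1. *$h$ has a repeated large factor with probability $O_p(1/n)$;*
2. *$h$ is squarefree with type in $\mathcal T$ with probability $O_p(\pi_n(\mathcal T)^{1/2}+1/n)$.*

*Proof.* On monic polynomials $F$ of degree $n$, define

$$w_1(F)=\#\{P\text{ large}:P^2\mid F\},\qquad w_2(F)=\mathbf 1\{F\text{ is squarefree with type in }\mathcal T\}.$$

Their means over all such $F$ satisfy $\overline w_1\le2p^{-L}$ and $\overline w_2\le\pi_n(\mathcal T)$. The second bound follows from Cauchy's formula for cycle types, since there are at most $p^d/d$ monic irreducibles of degree $d$.

*Character sums.* Let $\chi$ be a nonprincipal character whose modulus has degree at most $n$. We claim that

$$\sum_Fw_i(F)\chi(F)=O(4^np^{n/2})\qquad(i=1,2).\tag{11}$$

By (W), the sum of $\chi$ over monic polynomials of degree $k$ has modulus at most $2^np^{k/2}$. Writing $F=P^2F'$ therefore bounds the sum for $w_1$ by $n2^np^{n/2}$.

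For $w_2$, put $S_{d,j}=\sum_{\deg P=d}\chi(P)^j$. Taking the logarithmic derivative in (W) and removing proper prime powers gives $|S_{d,1}|\le(n+2)p^{d/2}/d$. For $j\ge2$ we have trivially $|S_{d,j}|\le p^{dj/2}$. The sum in (11) is a sum of coefficients of weighted degree $n$ in

$$\prod_P\bigl(1+\chi(P)y_{\deg P}\bigr)=\exp\Bigl(\sum_{d,j\ge1}\frac{(-1)^{j-1}}jS_{d,j}\,y_d^j\Bigr),$$

where $y_d$ has weight $d$. Replace the coefficients in the exponent by their absolute values, and put $y_d=(2\sqrt p)^{-d}$. This bounds the sum by $(2\sqrt p)^n\exp((n+2)\log2+O(1))$, which proves (11).

*The law of $h$.* We have

$$h=(T-\zeta)f_A-c^{\mathsf T}\operatorname{adj}(T-A)\,b.$$

By (R1), the modules defined by $A$ and $A^{\mathsf T}$ are both isomorphic to $\mathcal O=\mathbb F_p[T]/f_A$. In model (S) we use the same isomorphism for both. The map $(b,c)\mapsto c^{\mathsf T}\operatorname{adj}(T-A)b\bmod f_A$ is $\mathcal O$-bilinear. Its values generate $\mathcal O$, because the entries of $\operatorname{adj}(T-A)$ have greatest common divisor 1 when $A$ is cyclic. Hence

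$$h\equiv\kappa xy\ \text{ in model (I)},\qquad h\equiv\kappa x^2\ \text{ in model (S)}\pmod{f_A},$$

where $\kappa\in\mathcal O^\times$ and $x,y$ are independent uniform elements of $\mathcal O$.

It follows that $h$ and $f_A$ share a large irreducible factor with probability at most $2np^{-L}$. We discard this event. Let $F$ be monic of degree $n$, sharing no large irreducible factor with $f_A$. We bound $\mathbb P(h=F)$ by counting solutions modulo each $P^e\,\|\,f_A$. Modulo $F_0$ we use the trivial bound and (R2). At every other prime power, either $e=1$ or $F$ is a unit.

*Model (S).* Let $\chi_P$ be the quadratic character modulo $P$. Counting square roots gives

$$\mathbb P(h=F)\le p^{2-N}\prod_{P\mid f_A,\ P\nmid F_0}\bigl(1+\chi_P(\kappa F)\bigr).$$

The right side is nonnegative for every $F$. Multiply it by $w_i(F)$, sum over all monic $F$ of degree $n$, and expand the product. The empty product contributes $p^3\overline w_i$. There are at most $2^n$ other terms, each involving a nonprincipal character. By (11), they contribute $O_p((8/\sqrt p)^n)$. Both assertions follow.

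*Model (I).* Modulo $P$, the equation $\kappa xy=F$ has $|P|-1$ solutions if $P\nmid F$, and $2|P|-1$ solutions otherwise. If $F$ is a unit modulo $P^e$, it has at most $|P|^e$ solutions modulo $P^e$. Thus

$$\mathbb P(h=F)\le p^{2-N}\prod_{P\mid f_A}(1+\mathbf 1_{P\mid F}).$$

The mean square of this product over monic $F$ of degree $n$ is $\prod_{P\mid f_A}(1+3/|P|)$. By (R3), this is at most $e^{3p}$. By Cauchy–Schwarz, the polynomials with $w_i(F)\ge1$ have total probability $O_p(\overline w_i^{\,1/2})$. Both assertions follow. $\square$

For an admissible prime $p$, let $\mathcal G_p$ be the event that $A_{n-1}$ and $A_n$ are regular modulo $p$ and that $f_n\bmod p$ has no repeated large factor.

**Proposition 10.** *We have $\mathbb P(\mathcal G_p)=1-O(p^{-2})-o(1)$. On $\mathcal G_p$, either $f_n\bmod p$ is squarefree, or*

$$f_n\equiv(T-a)^2F\pmod p,\qquad F\text{ squarefree},\quad F(a)\ne0\tag{12}$$

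*for some $a\in\mathbb F_p$. The probability that both $\mathcal G_p$ and (12) hold is $O(1/p)+o(1)$.*

*Proof.* Condition on the corner entry. Consider the invariant event that $A_{n-1}$ is regular and $f_n\bmod p$ has a repeated large factor. By Lemma 9(1) and Theorem 2, it has probability $o(1)$. Lemma 8 now gives the estimate for $\mathbb P(\mathcal G_p)$.

The dichotomy follows from (R2). On $\mathcal G_p$, condition (12) implies $\Lambda_n\twoheadrightarrow\mathbb F_p[T]/(T-a)^2$. Summing Corollary 7(1) over $a$ gives the last assertion. $\square$

## 6. Proof of Theorem 1

All primes below are admissible and at least $p_0$.

### Step 1. There is no rational factor of bounded degree

Fix $k_0\ge1$. Let $X_p$ be the number of distinct monic irreducible factors of $f_n\bmod p$ of degree at most $k_0$. If $f_n$ has a rational factor of degree between 1 and $k_0$, then $X_p\ge1$ for every $p$.

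We have $P\mid f_n\bmod p$ exactly when $\Lambda_n\twoheadrightarrow\mathbb F_p[T]/P$. By the Chinese remainder theorem, such events for several distinct pairs $(p,P)$ all occur exactly when $\Lambda_n$ surjects onto the product of the corresponding fields.

Fix distinct primes $p_1,\ldots,p_j$, and put $\mu=\sum_{d\le k_0}1/d$. By Corollary 7(3) and the prime polynomial theorem, each joint factorial moment of $(X_{p_1},\ldots,X_{p_j})$ of total order $r$ equals

$$\mu^r+O_{r,k_0}(p_0^{-1/2})+o(1).$$

Let $n\to\infty$ and then $p_0\to\infty$. By the method of moments, the vector converges in law to $j$ independent Poisson variables of mean $\mu$. Therefore

$$\limsup_{n\to\infty}\mathbb P(f_n\text{ has a rational factor of degree in }[1,k_0])\le(1-e^{-\mu})^j.$$

Since $j$ is arbitrary, this limit is 0.

### Step 2. Irreducibility

Fix 24 distinct primes, and let $q$ be their product. Condition on the corner entry. Let $E$ be the event that:

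* modulo each of the 24 primes, $A_{n-1}$ is regular and $f_n$ is squarefree; and
* for some $k\in(k_0,n/2]$, all 24 reductions of $f_n$ have a divisor of degree $k$.

This event is $G_{n-1}$-invariant. Under $\mathbb P^\circ$, given $A_{n-1}$, the borders modulo the 24 primes are independent and uniform. Lemma 9(2) and (EFG) give

$$\mathbb P^\circ(E)=O_q\Bigl(\sum_{k_0<k\le n/2}\bigl(k^{-0.043}+1/n\bigr)^{24}\Bigr)=O_q(k_0^{-0.03}).$$

By Theorem 2, $\mathbb P(E)=O_{\xi,q}(1/\log k_0)$ for large $k_0$.

By Proposition 10, the first condition in the definition of $E$ holds with probability $1-O(1/p_0)-o(1)$. If it holds and $f_n$ is reducible, then either $E$ occurs or $f_n$ has a rational factor of degree in $[1,k_0]$. Step 1 therefore gives

$$\limsup_{n\to\infty}\mathbb P(f_n\text{ is reducible})\le O(1/p_0)+O_{\xi,q}(1/\log k_0).$$

Let $k_0\to\infty$ and then $p_0\to\infty$. Thus $f_n$ is irreducible with probability $1-o(1)$.

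### Step 3. The Galois group contains $\mathrm{Alt}(n)$

Let $\mathcal T$ be the set of cycle types that occur in transitive subgroups of $S_n$ other than $S_n$ and $\mathrm{Alt}(n)$. By (LP), $\pi_n(\mathcal T)=o(1)$.

Fix one prime $p$. By Lemma 9(2) and Theorem 2, the event that $A_{n-1}$ is regular modulo $p$ and $f_n\bmod p$ is squarefree with type in $\mathcal T$ has probability $o(1)$. By Proposition 10, $f_n\bmod p$ is therefore squarefree with type outside $\mathcal T$ with probability $1-O(1/p)-o(1)$.

By Dedekind's theorem, this type is the cycle type of an element of the Galois group. The group is transitive with probability $1-o(1)$, by Step 2. Letting $p\to\infty$ shows that it contains $\mathrm{Alt}(n)$ with probability $1-o(1)$.

### Step 4. Some prime divides the discriminant exactly once

Choose a finite set $\mathcal P$ of primes, all at least $p_0$, with

$$\sigma:=\sum_{p\in\mathcal P}\frac1p\ge p_0.$$

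Let $W$ be the number of pairs $(p,a)$ with $p\in\mathcal P$ and $0\le a<p$ such that $\Lambda_n\twoheadrightarrow\mathbb F_p[T]/(T-a)^2$. The targets for two different pairs have comaximal annihilators. Corollary 7(3) therefore gives

$$\mathbb EW=(1+O(1/p_0))\,\sigma+o(1),\qquad\mathbb E\,W(W-1)\le(1+O(1/p_0))\,\sigma^2+o(1).$$

Hence

$$\mathbb P(W\ge1)\ge\frac{(\mathbb EW)^2}{\mathbb EW^2}\ge1-O(1/p_0)-o(1).$$

Put $\mathfrak m_{p,a}=(p,T-a)\subset\mathbb Z[T]$. The ring $\mathbb Z[T]/\mathfrak m_{p,a}^2$ has $p^2(p-1)$ units. By Corollary 7(1), $\Lambda_n$ surjects onto it with probability $O(p^{-3})$.

Since $\sum_{p\ge p_0}p^{-2}=O(1/p_0)$, the following three statements hold together with probability $1-O(1/p_0)-o(1)$:

* $W\ge1$;
* $\mathcal G_p$ holds for every $p\in\mathcal P$;
* $\Lambda_n$ surjects onto none of the modules $\mathbb Z[T]/\mathfrak m_{p,a}^2$ with $p\in\mathcal P$ and $0\le a<p$.

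Assume they hold, and take a pair $(p,a)$ counted by $W$. Then (12) holds for this pair. A cyclic vector modulo $p$ lifts to a cyclic vector modulo $p^2$, so

$$\Lambda_n/p^2\Lambda_n\cong\mathbb Z[T]/(p^2,f_n).$$

We know that $p$ divides $f_n(a)$ and $f_n'(a)$. If $p^2\mid f_n(a)$, then $(p^2,f_n)\subseteq\mathfrak m_{p,a}^2$. This would give an excluded surjection. So $p$ divides $f_n(a)$ exactly once.

By Hensel's lemma, $f_n=F_1F_2$ over $\mathbb Z_p$, where $F_1$ lifts the polynomial $F$ in (12) and $F_2$ is a monic quadratic, Eisenstein in $T-a$. As $p$ is odd, $\operatorname{disc}F_2$ has valuation 1. Both $\operatorname{disc}F_1$ and $\operatorname{Res}(F_1,F_2)$ are units. Thus $p$ divides $\operatorname{disc}f_n$ exactly once.

Letting $p_0\to\infty$ shows that such a prime exists with probability $1-o(1)$. The discriminant is then not a square, so the Galois group is not contained in $\mathrm{Alt}(n)$. Together with Steps 2 and 3, this proves Theorem 1. $\square$
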